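\documentclass[10pt]{amsart}
\usepackage{amsmath, amscd, amsthm}
\usepackage{amssymb, amsfonts}

\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\N}{\mathsf{N}}
\newcommand{\Sph}{\mathsf{S}}
\newcommand{\iso}{\cong}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\mcal}[1]{\mathcal{#1}}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Gal}{Gal}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

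\begin{document}
\title{The topological filtration on algebraic models of a manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Teh's conjecture predicts that the cycle maps $RL_qH_n(X)\to H_n(X(\R);\Z/2)$ are surjective. Heller and Voineagu gave counterexamples with $q=n$. We prove that every closed manifold has an algebraic model on which, whenever $2^{n-q}<2n$, the image is as small as it can be: it consists of the duals of polynomials in the Stiefel-Whitney classes. In particular, below the top degree these polynomials are the only classes which are algebraic on every model. A counterexample outside this range would require a function field whose level exceeds twice its transcendence degree.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective real variety of dimension $d$. All homology and cohomology groups have coefficients in $\F=\Z/2$. The reduced Lawson homology of Teh \cite{Teh} comes with cycle maps $RL_qH_n(X)\to H_n(X(\R))$. Their images $RT_qH_n(X)$ form the topological filtration
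$$
H_n(X(\R))_{alg}=RT_nH_n(X)\subseteq\cdots\subseteq RT_1H_n(X)\subseteq RT_0H_n(X)=H_n(X(\R)).
$$
Teh conjectured that this is a reindexing of the niveau filtration. Heller and Voineagu \cite{HV} computed the niveau filtration and found that the conjecture amounts to the following.

\begin{conjecture}[{\cite[Conjecture 7.9]{Teh}}]\label{teh}
$RT_qH_n(X)=H_n(X(\R))$ for $0\leq q\leq n$.
\end{conjecture}

Their main theorem is that it is false. Their counterexamples are blow-ups of projective space along curves, and have $q=n$. This leaves open whether the later steps of the filtration can be proper, how small they can be, and on which manifolds.

There is one evident lower bound. For a closed manifold $M$, write $SW^*(M)\subseteq H^*(M)$ for the subring generated by the Stiefel-Whitney classes. These classes are algebraic on every algebraic model of $M$, that is, on every smooth projective $X$ with a diffeomorphism $X(\R)\iso M$ \cite{BH}. Our main result is that this bound is attained, on every manifold and by a single model.

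\begin{theorem}\label{main}
Every closed smooth manifold $M$ of dimension $d\geq1$, connected or not, has an algebraic model $X$ such that
$$
RT_qH_n(X)=SW^{d-n}(M)\cap[M]\qquad\text{for all $q\leq n\leq d$ with $2^{n-q}<2n$.}
$$
\end{theorem}

Taking $M=S^n\times S^{d-n}$ we see that Conjecture \ref{teh} fails for each such pair $(q,n)$ in each dimension $d\geq n$. The $d$-torus has a model on which all these groups vanish for $n<d$.

We prove a more general statement, in which additional classes may be prescribed to be algebraic and the whole motivic cohomology of weight less than $d$ is controlled. Let $P$ be a smooth projective real variety such that all of $H_*(P(\R))$ is algebraic, and let $f:M\to P(\R)$ be continuous. A \textit{model of $(M,f)$} is an algebraic model $X$ of $M$ with a morphism $X\to P$ which is homotopic to $f$ on real points. Write $A(M,f)\subseteq H^*(M)$ for the subring generated by $SW^*(M)$, by $f^*H^*(P(\R))$ and by $H^d(M)$. It is algebraic on every model of $(M,f)$.

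\begin{theorem}\label{general}
Let $A=A(M,f)$. There is a model $X$ of $(M,f)$ with the following properties.
\begin{enumerate}
\item For all $j$ and all $c<d$, the image of the restriction map
$$H^j_{\mcal M}(X;\F(c))\to H^j_{et}(X)\to\textstyle\bigoplus_iH^i(M)$$
is contained in $A$.
\item The ring of algebraic classes in $H^*(X(\R))$ is equal to $A$.
\item $RT_qH_n(X)=A^{d-n}\cap[M]$ for all $q\leq n\leq d$ with $2^{n-q}<2n$.
\end{enumerate}
\end{theorem}

Theorem \ref{main} is the case where $P$ is a point. Taking for $P$ a product of Grassmannians, we can prescribe the Stiefel-Whitney classes of any finite set of vector bundles. Results of the type (2) were proved by Bochnak and Kucharz in codimension one \cite{BK89} and, for orientable manifolds, in codimension two \cite{BK93}. Kucharz obtained further cases \cite{K02}, notably for spin manifolds \cite{K09}. Here there is no restriction on the codimension or on the manifold.

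The case $n=d$ of (3) concerns the separation of connected components by unramified cohomology, a problem which goes back to \cite{CTP}. Benoist and Lerbet \cite{BL} give obstructions to such a separation in degrees at most $3$. On our models, unramified classes of degree $c$ separate no components at all when $2^c<2d$. The bound $c<d$ in (1) is optimal, since $H^d_{et}(X)$ always separates the components by a theorem of Krasnov (see \cite[Theorem 1.1]{BL}).

We do not decide Conjecture \ref{teh} when $q\geq1$ and $2^{n-q}\geq2n$. These cases are tied to a problem on sums of squares. Recall that the level of a non-real field is the least number of squares with sum $-1$. For a function field of transcendence degree $e$ over $\R$ it is at most $2^e$ \cite{Pf}; see \cite{BW} for recent work on this bound.

\begin{theorem}\label{level}
If Conjecture \ref{teh} fails for $(q,n)$ on some smooth projective variety, then there is a non-real function field over $\R$ of transcendence degree $n-1$ and level at least $2^{n-q}$.
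\end{theorem}

Thus the range in Theorem \ref{main} is the entire range of failure, unless the level of some function field of positive transcendence degree $e$ exceeds $2e$. In the other direction we obtain function fields of transcendence degree $2^j$ and level at least $2^{j+1}$ (Corollary \ref{fields}).

The proof of Theorem \ref{general} is organized around \textit{inert} classes, introduced in Section \ref{sec:inert}. These are \'etale classes which vanish on all motivic homology of positive weight. In Section \ref{sec:deg} we produce them by degenerating a hypersurface to the norm of a divisor on a finite cover. This idea is adapted from Koll\'ar's counterexamples to the integral Hodge conjecture \cite{Kol}. The usual specialization argument is not available over $\R$, because the real points of a parameter space of cycles need not reach the degenerate fiber. We therefore degenerate along a whole hyperplane and use a Lefschetz theorem. In Section \ref{sec:models} we combine this with bordism theory to make every class orthogonal to $A$ inert. In Section \ref{sec:filt} we pass from motivic cohomology to reduced Lawson homology, using Milnor operations in the manner of \cite{V2}. Only this last step needs the inequality $2^{n-q}<2n$.

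\section{Preliminaries}

A variety is a separated scheme of finite type over $\R$. Let $G=\Gal(\C/\R)=\{1,\sigma\}$ and let $\omega\in H^1_{et}(\spec\R)$ be the class of $-1$. The \'etale cohomology of a variety $Y$ is the Borel cohomology of $Y(\C)$. Restriction to the real points gives a map
\begin{equation}\label{res}
H^m_{et}(Y)\to\bigoplus_iH^i(Y(\R))\,\omega^{m-i},\qquad \xi\mapsto\sum_i[\xi]_i\,\omega^{m-i},
\end{equation}
which is an isomorphism for $m>2\dim Y$. We put $[\xi]=\sum_i[\xi]_i$. Let $X$ be smooth and projective of dimension $d$, and let $w$ be the total Stiefel-Whitney class of $X(\R)$. For $\xi\in H^m_{et}(X)$ with $m\geq2d$, the localization formula in equivariant cohomology reads
\begin{equation}\label{loc}
\int_X\xi=\big\langle[\xi]\,w^{-1},[X(\R)]\big\rangle\,\omega^{m-2d}.
\end{equation}

Write $H^{a,b}$ for mod $2$ motivic cohomology, $\HH$ for the spectrum representing it, and $\rho\in H^{1,1}(\R)$, $\tau\in H^{0,1}(\R)$ for the generators. Their \'etale classes are $\omega$ and $1$. We use the notation $[z]_i$ and $[z]$ also for motivic classes. Let $\mcal H^b$ be the Zariski sheaf associated to $H^b_{et}$. By the Milnor conjecture \cite{V2}, for smooth $X$ we have $(\HH/\tau)^{p+b,b}(X)=H^p(X;\mcal H^b)$, and so an exact sequence
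\begin{equation}\label{tauseq}
H^{p+b,b-1}(X)\xrightarrow{\tau}H^{p+b,b}(X)\to H^p(X;\mcal H^b)\xrightarrow{\partial}H^{p+b+1,b-1}(X).
\end{equation}
Evaluation at real points induces $\sgn:H^p(X;\mcal H^b)\to H^p(X(\R))$. It sends the image of $z\in H^{p+b,b}(X)$ to $[z]_p$, and for $p=b$ this is the Borel-Haefliger class of $z$ \cite[Section 6]{HV}. In particular $[z]_p$ only depends on $z$ modulo $\tau$.

Let $\pi:X_\C\to X$ be the projection and put $\mcal K^b=\ker(\mcal H^b\to\pi_*\mcal H^b)$.

\begin{lemma}\label{sheaf}
Let $X$ be smooth and projective of dimension $d$, and let $c=d-q\geq1$ and $p=d-n$. Then $RT_qH_n(X)$ is Poincar\'e dual to the image of $\sgn:H^p(X;\mcal K^{c+1})\to H^p(X(\R))$.
\end{lemma}
\begin{proof}
By duality and the collapse of the coniveau spectral sequence \cite[Sections 2 and 4]{HV}, we have $RL_qH_n(X)=H^p(X;\mcal{RL}^c\mcal H^0)$. The cycle map is induced by a map of sheaves, whose composite with $\mcal H^c\to\mcal{RL}^c\mcal H^0$ is evaluation at real points \cite[Section 6]{HV}.

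Let $Y$ be the spectrum of a local ring of $X$ and let $\mcal Z$ be the simplicial group of mod $2$ cocycles of codimension $c$ on $Y_\C$. The groups $\pi_s\mcal Z^G$ and $\pi_s\mcal Z$ vanish for $s<c$, and for $s=c$ they are $H^c_{et}(Y)$ and $H^c_{et}(Y_\C)$. The fiber sequences $\mcal Z^G\to\mcal Z\to\mcal Z^{av}$ and $\mcal Z^{av}\to\mcal Z^G\to\mcal R^c(Y)$ then identify $RL^cH^0(Y)$ with the cokernel of the first map in the exact sequence
$$
H^c_{et}(Y_\C)\xrightarrow{\pi_*}H^c_{et}(Y)\xrightarrow{\omega}H^{c+1}_{et}(Y)\to H^{c+1}_{et}(Y_\C).
$$
Hence $\omega$ induces an isomorphism $\mcal{RL}^c\mcal H^0\iso\mcal K^{c+1}$. Multiplication by $\omega$ does not change the value at a real point.
\end{proof}

We work in Voevodsky's category of effective motives over $\R$ with coefficients in $\F$ \cite{MVW}. It embeds fully faithfully in the category of all motives. A variety $Y$, a pair $(Y,Y')$, or a simplicial such object has a motive $\M(Y)$, $\M(Y,Y')$. This satisfies descent for Nisnevich covers and for finite closed covers. The sections of a motive $\N$ over $\spec\C$ form an object $\N(\C)$ of the derived category $D(G)$ of $\F[G]$-modules. By the theorem of Suslin and Voevodsky \cite[Lectures 9 and 10]{MVW} this is the \'etale realization of $\N$, so that
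$$
H^m_{et}(\N)=\Hom_{D(G)}(\N(\C),\F[m]),\qquad H^m_{et}(\N(1))=H^m_{et}(\N).
$$

\section{Inert classes}\label{sec:inert}

\begin{definition}
Let $Y$ be a projective variety. A class $\xi\in H^m_{et}(Y)$ is \textit{inert} if $z^*\xi=0$ for every effective motive $\N$ and every morphism $z:\N(1)\to\M(Y)$.

For $u\in H^n(Y(\R))$ and $m>2\dim Y$, let $u_m\in H^m_{et}(Y)$ correspond to $u\,\omega^{m-n}$ under (\ref{res}). We call $u$ \textit{inert} if $u_m$ is inert for some $m$, and hence for all larger $m$.
\end{definition}

In the language of \cite{KS}, an inert class is one which factors through the birational motive of $Y$. Inert classes form a subgroup and are stable under pullback. A class on a disjoint union is inert if it is so on each part.

Let $\check C$ be the \v Cech nerve of $\spec\C\to\spec\R$. We have $H^*_{et}(\check C\times X)=H^*_{et}(X)$, so $[z]$ is defined for a motivic class $z$ on $\check C\times X$. The next statement is the reason for the definition.

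\begin{proposition}\label{orth}
Let $X$ be smooth and projective of dimension $d$. Let $A\subseteq H^*(X(\R))$ be a graded subring containing the Stiefel-Whitney classes, and suppose that every homogeneous class in its orthogonal complement $A^\perp$ for the Poincar\'e pairing is inert. Then $[z]\in A$ for every $z\in H^{j,c}(\check C\times X)$ with $c<d$.
\end{proposition}
\begin{proof}
By duality $z$ is a morphism $\M(\check C)(d-c)[2d-j]\to\M(X)$, and it pulls $\xi$ back to $\int_X\xi z$. Take $\xi=u_m$ with $u\in A^\perp$ and $m$ large. Since $d-c\geq1$ the integral vanishes, and (\ref{loc}) gives $\langle u\,[z]\,w^{-1},[X(\R)]\rangle=0$. Hence $[z]w^{-1}\in A$, and so $[z]\in A$.
\end{proof}

Inertness is detected by a cohomology theory. For an effective motive $\N$ put $\N'=\underline{\Hom}(\F(1),\N)$, the internal Hom of effective motives, and
$$
E^m(\N)=H^m_{et}(\N'(1))=\Hom_{D(G)}(\N'(\C),\F[m]).
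$$
The functor $\N\mapsto\N'$ is exact and commutes with sums. We write $E^m(Y)$ and $E^m(Y,Y')$ for the values on varieties and pairs. The evaluation $\N'(1)\to\N$ gives a natural map $H^m_{et}(Y)\to E^m(Y)$. By adjunction, its kernel is the group of inert classes.

\begin{lemma}\label{E}
\begin{enumerate}
\item The complex $\M(Y,Y')'(\C)$ has no homology in negative degrees. In particular $E^m(Y,Y')=0$ for $m<0$.
\item A morphism of motives which becomes an isomorphism over $\C$ induces an isomorphism on $E^*$.
\item Let $Y$ be a simple normal crossing divisor in a smooth variety $W$. The presheaf $V\mapsto E^m(V,V\times_WY)$ on the small \'etale site of $W$ has zero sheafification.
\end{enumerate}
\end{lemma}
\begin{proof}
The complex $\N'(\C)[-1]$ computes the reduced hypercohomology of $\mathbb G_{m,\C}$ with coefficients in $\N$. This gives (2). It also gives (1), because homotopy invariant sheaves with transfers have no higher cohomology on $\mathbb G_{m,\C}$.

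On smooth varieties $E^m$ is a homotopy invariant presheaf with transfers, killed by $2$. By Suslin rigidity \cite[Theorem 7.20]{MVW} its \'etale sheafification is locally constant with stalk $E^m(\spec\C)$. This group is zero since $\underline{\Hom}(\F(1),\F)=0$. If $Y_0\subseteq W$ is smooth and closed, an \'etale cover of $V\times_WY_0$ is refined by the restriction of an \'etale cover of $V$. So $V\mapsto E^m(V\times_WY_0)$ has zero sheafification as well. Now (3) follows from the sequence of a pair and the Mayer-Vietoris sequences for the components of $Y$.
\end{proof}

It is enough to test inertness on one motive of bounded size. Let $\Sph_m$ be the complex $\M(\spec\C)\to\cdots\to\M(\spec\C)$ in homological degrees $m,\dots,0$, with differentials $1+\sigma$.

\begin{lemma}\label{test}
If $\xi\in H^m_{et}(Y)$ is not inert, there is a morphism $z:\Sph_m(1)\to\M(Y)$ with $z^*\xi\neq0$.
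\end{lemma}
\begin{proof}
Represent $\M(Y)'(\C)$ by a complex $F$ of free $\F[G]$-modules in degrees $\geq0$. Then $E^m(Y)$ is dual to $H_m(F_G)$. Choose $x_m\in F_m$ representing a class on which $\xi$ does not vanish. We have $\partial x_m=(1+\sigma)x_{m-1}$ for some $x_{m-1}$. Then $(1+\sigma)\partial x_{m-1}=0$, so by freeness $\partial x_{m-1}=(1+\sigma)x_{m-2}$, and so on. The $x_i$ define a chain map $\Sph_m(\C)\to F$ whose composite with $\xi$ is nonzero. Since $\Sph_m$ is a finite extension of shifts of $\M(\spec\C)$, we have
$$\Hom_{D(G)}(\Sph_m(\C),F)=\Hom(\Sph_m,\M(Y)')=\Hom(\Sph_m(1),\M(Y)),$$
and we let $z$ be the corresponding morphism.
\end{proof}

\section{Degenerations}\label{sec:deg}

We begin with the substitute for specialization.

\begin{proposition}\label{lef}
Let $B=\P^{r+1}$, let $Z\subseteq B$ be the hyperplane at infinity, and let $p:\mcal X\to B$ be a projective morphism defined over a subfield $k\subseteq\R$. Let $\xi\in H^m_{et}(\mcal X)$, with $m\leq r$, be inert on $\mcal X_Z=p^{-1}(Z)$. If the coordinates of $b\in\A^{r+1}(\R)$ are algebraically independent over $k$, then $\xi$ is inert on $\mcal X_b$.
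\end{proposition}
\begin{proof}
We use the categories of motives over a base of characteristic zero, with their six operations, their continuity property, and the \'etale realization, which commutes with the operations on constructible objects \cite{CD}. For a variety $a:Y\to\spec\R$, the motive $a_*\F$ is the dual $\M(Y)^\vee$.

Suppose that $\xi$ is not inert on $\mcal X_b$. Dualizing the morphism of Lemma \ref{test}, we get a morphism $b^*p_*\F=\M(\mcal X_b)^\vee\to\Sph_m^\vee(-1)$ whose realization does not kill $\xi$. Through $b$, the field $\R$ is a filtered union of smooth algebras over the coordinate ring of $\A^{r+1}_k$. By continuity the morphism is defined over one of them. Extending scalars from $k$ to $\R$, we obtain a smooth morphism $h:T\to B$, a real point $t$ above $b$, and a morphism
$$
\zeta:h^*p_*\F\to\Sph_m^\vee(-1)
$$
of motives over $T$ whose fiber at $t$ is the given one. After cutting $T$ by hypersurfaces through $t$ and shrinking, we may assume that $T$ is affine and $h$ is \'etale. Let $\mcal S$ be the realization of $\Sph_m^\vee(-1)$, a complex of $G$-modules in cohomological degrees $\geq0$. The class
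$$
\theta=\zeta(\xi)\in H^m_{et}(T;\mcal S)=H^m_{et}(B;Rh_*\mcal S)
$$
is nonzero at $t$. We show that $\theta=0$.

Let $i:Z\to B$ be the inclusion and $a:Z\to\spec\R$ the structure map. Applying $a_*i^*$ to the adjoint of $\zeta$ gives a morphism
\begin{equation}\label{near}
\M(\mcal X_Z)^\vee\to\big(a_*i^*h_*\Sph_m^\vee\big)(-1),
\end{equation}
whose realization sends $\xi|_{\mcal X_Z}$ to $i^*\theta\in H^m_{et}(Z;i^*Rh_*\mcal S)$. We claim that $a_*i^*h_*\Sph_m^\vee$ is the dual of an effective geometric motive. It suffices to prove this for $a_*i^*h'_*\F$, where $h':T_\C\to B$. Choose an open immersion $j:T_\C\to\overline T$ into a smooth variety proper over $B$, with simple normal crossing boundary. By purity $j_*\F$ is a finite extension of motives $\F_D(-l)[-l]$, where $D$ is an intersection of $l\geq0$ boundary components. By proper base change, $a_*i^*h'_*\F$ is a finite extension of the duals of the motives $\M(D\times_BZ)(l)[l]$. This proves the claim. So (\ref{near}) is dual to a morphism $\N(1)\to\M(\mcal X_Z)$ with $\N$ effective, and the hypothesis gives $i^*\theta=0$.

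Therefore $\theta$ comes from $H^m_c(\A^{r+1};Rh_*\mcal S)$. As $h$ is \'etale and affine, $Rh_*\F[r+1]$ is perverse. By Artin's vanishing theorem \cite[4.1.2 and 4.1.3]{BBD} we have $H^j_c(\A^{r+1}_\C;Rh_*\F)=0$ for $j\leq r$. The same holds with $\mcal S$ in place of $\F$, since $\mcal S$ lies in degrees $\geq0$, and then over $\R$ by the Hochschild-Serre spectral sequence. Hence $\theta=0$, a contradiction.
\end{proof}

Let $U\to W$ be an \'etale surjection of varieties. We say that a morphism $S\to W$ \textit{splits} $U$ if $U\times_WS_\C\to S_\C$ is a Nisnevich cover, that is, if each of its fibers has a rational point.

\begin{proposition}\label{glue}
Let $W$ be smooth and projective, let $Y\subseteq W$ be a simple normal crossing divisor, possibly empty, and let $\xi\in H^m_{et}(W)$ be inert on $Y$. There is an \'etale surjection $U\to W$ with the following property. Let $g:S\to W$ be a morphism from a projective variety which is a union of closed subvarieties $S_1$ and $S_2$, where $g(S_1)\subseteq Y$ and $S_2$ splits $U$. Then $g^*\xi$ is inert.
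\end{proposition}
\begin{proof}
The image of $\xi$ in $E^m(W)$ lifts to some $\lambda\in E^m(W,Y)$. For an \'etale surjection $U\to W$ with \v Cech nerve $U_\bullet$, Lemma \ref{E}(1) gives a first quadrant spectral sequence
$$
E^b(U_a,U_a\times_WY)\Longrightarrow E^{a+b}(U_\bullet,U_\bullet\times_WY).
$$
By Lemma \ref{E}(3), any element on the left dies on an \'etale cover $V$ of $U_a$. By Artin's theorem (\cite[Theorem 4.1]{Ar}, \cite[III.2.19]{Mi}), there is an \'etale surjection $U'\to U$ such that $U'_a\to U_a$ factors through $V$. So refining $U$ raises the filtration of the pullback of $\lambda$. After at most $m+1$ refinements, $\lambda$ vanishes in $E^m(U_\bullet,U_\bullet\times_WY)$. We fix such a $U$.

Put $Y_2=S_2\times_WY$. The maps
$$
E^m(S,S\times_WY)\to E^m(S_2,Y_2)\to E^m(U_\bullet\times_WS_2,\,U_\bullet\times_WY_2)
$$
are isomorphisms. For the first this is descent for closed covers. For the second it is Nisnevich descent over $\C$ together with Lemma \ref{E}(2). The image of $\lambda$ in the last group is zero. Hence $g^*\lambda=0$, and $g^*\xi$ vanishes in $E^m(S)$.
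\end{proof}

We next construct complete families of divisors which split a given cover. The point is that the absolute Galois group of a field containing $\C$ is torsion-free.

\begin{lemma}\label{cover}
Let $W$ be smooth, projective and connected, let $U\to W$ be an \'etale surjection, and let $e\geq1$. There is a normalization $\phi:\widetilde W\to W$ of $W$ in a finite Galois extension of $\R(W)$ with the following property. If $\kappa\supseteq\C$ is a field and $x\in W(\kappa)$ lifts to $\widetilde W$ over an extension of degree $\leq e$, then $x$ lifts to $U(\kappa)$.
\end{lemma}
\begin{proof}
The property is preserved when $\widetilde W$ is enlarged. By noetherian induction it suffices, given an integral closed subvariety $T\subseteq W$, to obtain it for the points $x$ of a dense open subset of $T$.

Let $k_1$ be a finite Galois extension of $\R(T)$ which contains $\sqrt{-1}$ and over which the generic point of $T$ lifts to $U$. Let $\Pi$ be the absolute Galois group of $\R(T)(\sqrt{-1})$. For a finite Galois extension $k_2$ of $\R(T)$ containing $k_1$, consider the closed set of $\gamma\in\Pi$ such that $\gamma^{e!}$ is trivial on $k_2$ but $\gamma$ is not trivial on $k_1$. These sets decrease as $k_2$ grows. Their intersection is empty, because $\Pi$ is torsion-free by the Artin-Schreier theorem. By compactness one of them is empty, and we fix the corresponding $k_2$.

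Choose an affine open $W_0\subseteq W$ meeting $T$, and a monic polynomial $\varphi$ over $\mcal O(W_0)$ whose restriction to $T$ is the minimal polynomial of a primitive element of $k_2$. Over a dense open $T_0\subseteq T\cap W_0$, the zeros of $\varphi$ form a Galois \'etale cover $T_2\to T_0$, and its quotient $T_1$ corresponding to $k_1$ maps to $U$ over $W$. Let $\widetilde W$ be the normalization of $W$ in a splitting field of $\varphi$. The roots of $\varphi$ are regular above $W_0$, so each field-valued point of $\widetilde W$ above $T_0$ gives a point of $T_2$.

Suppose that $x\in T_0(\kappa)$ lifts to $\widetilde W$ over an extension of degree $\leq e$. Then the image of the absolute Galois group of $\kappa$ in $\Gal(k_2/\R(T))$ has order $\leq e$. This image fixes $\sqrt{-1}$, so it acts trivially on $k_1$ by the choice of $k_2$. Hence $x$ lifts to $T_1(\kappa)$, and so to $U(\kappa)$.
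\end{proof}

\begin{lemma}\label{norm}
In Lemma \ref{cover} take $e=\dim W+r$, and let $\delta$ be the degree of $\phi$. Let $J$ be a line bundle on $W$ such that $\phi_*\mcal O\otimes J$ is globally generated. Then there is a form $\nu(x_0,\dots,x_r)$ of degree $\delta$, with coefficients in $H^0(W,J^{\delta})$, whose zero locus in $W\times\P^r$ splits $U$.
\end{lemma}
\begin{proof}
Let $a_0,\dots,a_r$ be general real sections of $\phi^*J$. The sets of $e+1$ distinct points in a geometric fiber of $\phi$ form a family of dimension at most $\dim W$. On each such set, sections of $\phi^*J$ take arbitrary values. An $(e+1)\times(r+1)$ matrix fails to be injective in codimension $e+1-r>\dim W$. Hence, over any field extension, no nontrivial combination $\sum x_ja_j$ vanishes at more than $e$ points of a geometric fiber.

Let $\nu$ be the norm of $\sum x_ja_j$, that is, the product of its Galois conjugates. Let $(y,x)$ be a $\kappa$-point of its zero locus, with $\kappa\supseteq\C$. The zeros of $\sum x_ja_j$ in the geometric fiber over $y$ form a nonempty Galois-stable set with at most $e$ elements. So $y$ lifts to $U(\kappa)$ by Lemma \ref{cover}.
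\end{proof}

The following theorem is the form in which we use these results.

\begin{theorem}\label{hyp}
Let $W$ be smooth and projective, let $L_0$ be a line bundle on $W$, and let $M\subseteq W(\R)$ be a closed smooth hypersurface dual to $w_1(L_0(\R))$. Let $Y_1,\dots,Y_l$ be simple normal crossing divisors, and suppose that for each $i$ we have $L_0\iso\mcal O(D_i)$ for some divisor $D_i$ supported on $Y_i$. Then there is a smooth hypersurface $X\subseteq W$, with $X(\R)$ isotopic to $M$, such that every class in $H^n(W(\R))$, for any $n$, which is inert on some $Y_i$ is inert on $X$.
\end{theorem}
\begin{proof}
We may assume that $W$ is connected. There are finitely many pairs $(u,i)$ with $u$ inert on $Y_i$. Choose $m$ so that $u_m$ is inert on $Y_i$ for all of them, and choose $U$ as in Proposition \ref{glue} for all of them. Take $r=m$, and let $\phi$ and $\delta$ be as in Lemma \ref{norm}. Choose divisors $D_i'$ supported on $Y_i$ such that $D_i+\delta D_i'$ is effective, with equation $y_i$.

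The hypersurface $M$ is the transverse zero locus of a smooth section of $L_0(\R)$. Approximate it by a rational section which is regular at the real points \cite[Theorem 12.3.2]{BCR}. Its poles can be cleared by a section without real zeros of an ample line bundle. Let $J$ be a large power of that bundle. Then $L=L_0\otimes J^\delta$ is very ample and has a section $s_0$ whose real zero locus is transverse and isotopic to $M$. By Bertini's theorem we may assume that $s_0$ has smooth zero scheme. We may also assume that Lemma \ref{norm} applies to each $J(-D_i')$. It gives forms $\nu_i$, and $y_i\nu_i$ has coefficients in $H^0(W,L)$.

Let $k_0\subseteq\R$ be a finitely generated field of definition for these data. Choose small vectors $x^{(1)},\dots,x^{(l)}\in\R^{r+1}$ whose coordinates are together algebraically independent over $k_0$. Let $X$ be the zero locus of
$$
s=s_0+\sum_iy_i\,\nu_i(x^{(i)}).
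$$
It is smooth, and $X(\R)$ is isotopic to $M$. Fix $(u,i)$, and let $\mcal X\subseteq W\times\P^{r+1}$ be given in homogeneous coordinates $[x:t]$ by
$$
t^\delta\big(s-y_i\nu_i(x^{(i)})\big)+y_i\nu_i(x)=0 .
$$
This family is defined over the field generated over $k_0$ by the $x^{(j)}$ with $j\neq i$. Its fiber at $[x^{(i)}:1]$ is $X$. Over $t=0$ it is the union of $\{y_i=0\}$, which maps to $Y_i$, and $\{\nu_i=0\}$, which splits $U$. There $u_m$ is inert by Proposition \ref{glue}. So it is inert on $X$ by Proposition \ref{lef}.
\end{proof}

\section{Algebraic models}\label{sec:models}

We keep $P$ as in the introduction. Components of a model which have no real points will be discarded. The first lemma is a version of the relative Nash theorem \cite[Section 2.8]{AK}, and holds for any smooth projective $P$. We include the argument because we need to keep track of the complex points.

\begin{lemma}\label{nash}
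Let $g:X\to P$ be a morphism from a smooth projective variety of dimension $d$, possibly empty, all of whose components have real points. Let $D$ be a closed manifold of dimension $d+1$ containing $X(\R)$ as a two-sided hypersurface, and let $F:D\to P(\R)$ be a smooth map extending $g$. Then there are a smooth projective variety $W$ of dimension $d+1$, a morphism $W\to P$, and a smooth divisor $X'\subseteq W$ such that:
\begin{enumerate}
\item $D$ is a union of components of $W(\R)$, on which $W\to P$ is homotopic to $F$;
\item $X'(\R)=X(\R)$, and this identification extends to a birational morphism $X'\to X$.
\end{enumerate}
\end{lemma}
\begin{proof}
Realize $X(\R)$ as a nonsingular algebraic set in a Euclidean space. Embed $D$ in a larger space $\R^N$ so that near $X(\R)$ it coincides with $X(\R)\times\R$. Let $\mathrm{Gr}$ be the Grassmannian of $(N-d-1)$-planes, and realize $\Sigma=(P\times\mathrm{Gr})(\R)$ as a nonsingular algebraic set in a Euclidean space. For $y\in\Sigma$ write $\Lambda_y\subseteq\R^N$ for the corresponding plane. On a tubular neighborhood of $D$ with retraction $\varpi$, put $v(x)=x-\varpi(x)$, and let $\Phi(x)\in\Sigma$ consist of $F(\varpi(x))$ and the normal space at $\varpi(x)$.

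Both maps are regular on $X(\R)$. So they have $C^\infty$ approximations by regular maps $v'$ and $\Phi'$ to the ambient Euclidean spaces which agree with them on $X(\R)$ \cite[Lemma 2.8.1]{AK}. Consider the algebraic conditions
$$
\Phi'(x)-y\perp T_y\Sigma,\qquad v'(x)\perp\Lambda_y
$$
on $(x,y)\in\R^N\times\Sigma$. With $\Phi,v$ in place of $\Phi',v'$, they cut out the graph of $\Phi|_D$ transversally in a neighborhood of that graph. So in this neighborhood the conditions cut out transversally a manifold $D'\iso D$, and $D'$ contains the graph of $\Phi|_{X(\R)}$.

Let $W_0$ and $X_0$ be the Zariski closures of $D'$ and of this last graph in $\P^N\times P\times\mathrm{Gr}$. Then $D'$ is open and closed in $W_0(\R)$, and $W_0$ is smooth along $D'$. Near $D'$ the variety $X_0$ is isomorphic to a Zariski neighborhood of $X(\R)$ in $X$. By blow-ups away from $D'$ we make $W_0$ and the strict transform $X'$ of $X_0$ smooth, and make $X'\to X$ a morphism. This morphism is an isomorphism over a neighborhood of $X(\R)$, so $X'$ has no other real points.
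\end{proof}

Let $n\geq1$ and $K=K(\F,n)$. A closed $d$-manifold $M$ with a map $f:M\to P(\R)$ and a class $u\in H^n(M)$ has an unoriented bordism class $[M,f,u]\in\mathfrak N_d(P(\R)\times K)$. Call $(M,f,u)$ \textit{good} if $u$ is inert on some model of $(M,f)$. The empty triple is good, and so is a disjoint union of good triples.

\begin{proposition}\label{bord}
A triple which is bordant to a good triple is good.
\end{proposition}
\begin{proof}
Let $(M,f,u)$ be bordant to $(X(\R),g,u')$, where $g:X\to P$ is a morphism and $u'$ is inert. Let $D$ be the double of the bordism, with the map to $P(\R)\times K$ obtained by folding. Apply Lemma \ref{nash}, and extend the class in $H^n(D)$ by zero to $W(\R)$. On $X'$ this class is the pullback of $u'$, so it is inert. The hypersurfaces $M$ and $X'(\R)$ are homologous in $W(\R)$. Now apply Theorem \ref{hyp} with $L_0=\mcal O(X')$ and $Y_1=X'$.
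\end{proof}

\begin{proposition}\label{sum}
Let $X_1$ and $X_2$ be models of $(M,f)$. There is a model of $(M,f)$ on which every class that is inert on $X_1$ or on $X_2$ is inert.
\end{proposition}
\begin{proof}
Apply Lemma \ref{nash} to $X_1\sqcup X_2$ and $D=M\times S^1$, with $X_1(\R)$ and $X_2(\R)$ as two slices. We write $X_1,X_2$ again for the resulting disjoint divisors in $W$. A class on $M$ is pulled back to $D$ and extended by zero to $W(\R)$.

The bundle $\mcal O(X_2-X_1)$ is topologically trivial on $W(\R)$. By approximation it has a rational section with no real zeros or poles. So there is a rational function $\psi$ whose divisor is $X_1-X_2$ plus components without real points. Blow up away from the real points so that $\psi:W\to\P^1$ is a morphism and its fibers over $0$ and $\infty$ have simple normal crossing support. Replacing the $X_i$ by their strict transforms, these fibers are $X_1+F_1$ and $X_2+F_2$, where $F_1$ and $F_2$ have no real points. Put
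$$
L_0=\mcal O(X_1-F_2)\iso\mcal O(X_2-F_1),\qquad Y_1=X_1\cup|F_2|,\qquad Y_2=X_2\cup|F_1|.
$$
Both unions are disjoint, since their parts lie in different fibers. As $|F_1|$ and $|F_2|$ have no real points, a class which is inert on $X_i$ is inert on $Y_i$. Now apply Theorem \ref{hyp} to a slice of $M\times S^1$.
\end{proof}

\begin{theorem}\label{inert}
Every $(M,f)$ has a model on which all homogeneous classes in $A(M,f)^\perp$ are inert.
\end{theorem}
\begin{proof}
Write $A=A(M,f)$. Since $H^d(M)\subseteq A$, the space $A^\perp$ is zero in degree $0$. By Proposition \ref{sum} it suffices to show that $(M,f,u)$ is good for each $u\in A^\perp$ of degree $n\geq1$. We use the facts that bordism classes of maps are detected by their characteristic numbers, and that any lifts of a basis of homology form a basis of bordism over $\mathfrak N_*$ \cite[Section 17]{CF}.

First, $(M,f,0)$ is good. Indeed, by resolution of singularities a basis of $H_*(P(\R))$ is represented by smooth projective varieties over $P$, and $\mathfrak N_*$ is generated by smooth projective varieties. So $(M,f)$ is bordant to a morphism, and Proposition \ref{bord} applies.

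Second, let $(N',v')$ and $(N'',v'')$ be null-bordant manifolds with classes of degree $n$, and let $g:V\to P(\R)$ be a map from a closed manifold. Then
\begin{equation}\label{prod}
(V\times N'\times N'',\,g,\,v'+v'')
\end{equation}
is good. For the same triple with $v'$ alone bounds, because $N''$ does, and so it is good by Proposition \ref{bord}. The same holds with $v''$ alone. By Proposition \ref{sum} there is a model on which both $v'$ and $v''$ are inert.

It remains to see that $[M,f,u]$ is a sum of classes of these two kinds. Every class in $\widetilde H_*(K)$ is represented by a pair $(N,v)$ with $N$ null-bordant, as we may add a copy of $(N,0)$. Pontryagin products of two such classes are represented by the pairs $(N'\times N'',v'+v'')$. Choose pairs $(N_j,v_j)$ representing a basis $(e_j)$ of $\widetilde H_*(K)$ modulo products. Then
$$
[M,f,u]=[M,f,0]+\sum_j[V_j,g_j]\times[N_j,v_j]+\big(\text{classes of the form (\ref{prod})}\big)
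$$
for some $[V_j,g_j]\in\mathfrak N_*(P(\R))$. We show that all $[V_j,g_j]$ vanish.

Consider the characteristic numbers $\langle\vartheta(u)\,w_I\,f^*x,[M]\rangle$, where $\vartheta$ is a Steenrod operation, $w_I$ is a monomial in the Stiefel-Whitney classes, and $x\in H^*(P(\R))$. The ring $A$ is stable under Steenrod operations and contains the Wu classes. So $A^\perp$ is stable too, and these numbers vanish for $[M,f,u]$. They vanish for $[M,f,0]$. They vanish for (\ref{prod}), because $\vartheta$ is additive and the triples with $v'$ or $v''$ alone bound. Hence they vanish for the sum over $j$.

Suppose some $[V_j,g_j]$ is nonzero, and choose such a $j$ with $\dim N_j$ maximal. By Serre's computation of $H^*(K)$ \cite{Se}, the classes annihilating all Pontryagin products, that is, the primitive classes, are exactly the classes $\vartheta(\iota)$, where $\iota\in H^n(K)$ is the fundamental class. Take $\vartheta$ with $\vartheta(\iota)$ dual to $e_j$. Only the $j$th term contributes to the corresponding numbers, and it contributes $\langle w_I\,g_j^*x,[V_j]\rangle$. So all characteristic numbers of $[V_j,g_j]$ vanish, a contradiction. Thus $(M,f,u)$ is good by Proposition \ref{bord}.
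\end{proof}

\section{Filtrations in homology}\label{sec:filt}

A class in reduced Lawson homology need not lift to motivic cohomology. The next proposition shows that its cycle class nevertheless comes from a motivic class on $\check C\times X$, of a weight that we can bound.

\begin{proposition}\label{milnor}
Let $X$ be smooth, let $k\geq1$ and let $\beta\in H^p(X;\mcal K^{p+k+1})$. There is a motivic cohomology class $z'$ of weight $p+2^{k-1}$ on $\check C\times X$ such that $[z']_p=\sgn(\beta)$.
\end{proposition}
\begin{proof}
For an integer $j=\sum\epsilon_i2^i$ written in base $2$, put $|j|=\sum\epsilon_i$ and let $Q(j)=\prod Q_i^{\epsilon_i}$ be the corresponding product of Milnor operations. It has bidegree $(2j-|j|,\,j-|j|)$ and satisfies the Cartan formula
$$
Q(j)(xy)=\sum_{j'+j''=j}\rho^{|j'|+|j''|-|j|}\,Q(j')(x)\,Q(j'')(y);
$$
see \cite[Theorem 12.6 and Section 13]{V1}. We have $Q(1)\tau=\rho$, and $Q(j)\tau=0$ for $j\geq2$ for degree reasons. By induction,
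$$
Q(j)(\tau^a)=\binom aj\rho^{2j-|j|}\tau^{a-j}.
$$
Put $\ell=2^{k-1}$, $N=2\ell-k-1$ and $Q=Q(\ell-1)$, an operation of bidegree $(N,\ell-k)$. The two formulas give
\begin{equation}\label{Q}
Q(\tau^\ell x)=\tau^\ell Q(x),\qquad Q(\tau^{\ell-1}x)\equiv\rho^Nx\pmod\tau .
\end{equation}
Bistable operations are the graded endomorphisms of $\HH$ \cite[Theorem 1.1]{HKO}. Omitting suspensions, the first identity therefore yields a map of cofiber sequences
$$
\begin{CD}
\HH @>\tau>> \HH @>>> \HH/\tau @>\partial>> \HH\\
@VQVV @VQ\tau^{\ell-1}VV @V\overline QVV @VQVV\\
\HH @>\tau^\ell>> \HH @>>> \HH/\tau^\ell @>>> \HH .
\end{CD}
$$

Put $c=p+k$ and view $\beta$ as a class in $(\HH/\tau)^{p+c+1,c+1}(X)$. Then $\partial\beta\in H^{p+c+2,c}(X)$, and
$$Q\partial\beta\in H^{2(p+\ell)+1,\,p+\ell}(X)=0.$$
So $\overline Q\beta$ lifts to a class $z\in H^{p+b,b}(X)$, where $b=c+1+N=p+2\ell$.

The pullback of $\beta$ to $\check C\times X$ is zero. Indeed, the cohomology of $\check C\times X$ with coefficients in $\mcal H^{c+1}$ is the hypercohomology of $X$ with coefficients in the \v Cech complex beginning with $\pi_*\mcal H^{c+1}$. Pullback is induced by the augmentation, which kills $\mcal K^{c+1}$. It follows that $\overline Q\beta$ vanishes on $\check C\times X$, so that $z=\tau^\ell z'$ there. The class $z'$ has weight $p+\ell$, and $[z']=[z]$.

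It remains to compute $[z]_p$. The motivic cohomology of a field vanishes in degrees above the weight. So, by the coniveau spectral sequence, $\partial\beta$ vanishes on an open set $U$ whose complement has codimension at least $p+2$. On $U$ the class $\beta$ lifts to some $x\in H^{p+c+1,c+1}(U)$. By the diagram $z|_U\equiv Q(\tau^{\ell-1}x)$ modulo $\tau^\ell$, and by (\ref{Q}) we get $z|_U\equiv\rho^Nx$ modulo $\tau$. Hence $[z]_p=[x]_p=\sgn(\beta)$ on $U(\R)$. This suffices, because $H^p(X(\R))\to H^p(U(\R))$ is injective.
\end{proof}

\begin{proof}[Proof of Theorems \ref{general} and \ref{main}]
Let $X$ be the model given by Theorem \ref{inert}, so that Proposition \ref{orth} applies to $X$ and $A$. Pulling classes back from $X$ to $\check C\times X$ gives (1). Applied to $H^{2c,c}(X)$, this shows that algebraic classes of degree $c<d$ lie in $A$. Since $H^d(M)\subseteq A$ and $A$ is algebraic, we get (2).

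Statement (2) is the case $q=n$ of (3), and it gives $A^{d-n}\cap[M]\subseteq RT_qH_n(X)$ for all $q\leq n$. Let $k=n-q\geq1$ and $p=d-n$. By Lemma \ref{sheaf}, a class in $RT_qH_n(X)$ is dual to $\sgn(\beta)$ for some $\beta\in H^p(X;\mcal K^{p+k+1})$. By Proposition \ref{milnor} it is dual to $[z']_p$, where $z'$ has weight $d-n+2^{k-1}$. If $2^k<2n$ this weight is less than $d$, and $[z']_p\in A$ by Proposition \ref{orth}. This proves (3). Theorem \ref{main} is the case $P=\spec\R$.
\end{proof}

We end with the relation to levels. The use of a separating function follows \cite{CTP}.

\begin{proof}[Proof of Theorem \ref{level}]
We have $q\geq1$. Put $k=n-q$; there is nothing to prove if $k=0$. Let $k\geq1$ and suppose that every non-real function field of transcendence degree $n-1$ has level less than $2^k$. Over such a field the Pfister form $2^k\langle1\rangle$ is isotropic, and so $\omega^k=0$.

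Let $X$ be smooth and projective and let $\alpha\in H_n(X(\R))$. By Thom's theorem and Lemma \ref{nash}, there is a morphism $g:W\to X$ from a smooth projective variety of dimension $n$ with $\alpha=g_*[D]$, where $D$ is a union of components of $W(\R)$. By the Stone-Weierstrass theorem there is a rational function $\psi$ on $W$, regular at the real points, which is negative on $D$ and positive on the other components. The components of its divisor have no real points, so $\omega^k$ vanishes in their function fields. Hence the symbol $(\psi)\,\omega^k$ is unramified. It vanishes over $\C$, so it is a section of $\mcal K^{k+1}$, and its sign is the characteristic function of $D$. By Lemma \ref{sheaf} we have $[D]\in RT_qH_n(W)$. Pushing forward gives $\alpha\in RT_qH_n(X)$. So Conjecture \ref{teh} holds for $(q,n)$.
\end{proof}

\begin{corollary}\label{fields}
For every $j\geq0$ there is a non-real function field over $\R$ of transcendence degree $2^j$ and level at least $2^{j+1}$.
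\end{corollary}
\begin{proof}
Apply Theorems \ref{main} and \ref{level} with $n=2^j+1$, $q=n-j-1$ and $M=S^n\sqcup S^n$.
\end{proof}

For $j=1$ this is a consequence of the theorem of Cassels, Ellison and Pfister \cite{CEP}. By comparison, function fields of anisotropic quadrics reach level $2^{j+1}$ only in dimension $2^{j+1}-1$.

\begin{thebibliography}{MVW06}

\bibitem[AK92]{AK} S. Akbulut and H. King, \emph{Topology of real algebraic sets}, MSRI Publications, vol.~25, Springer, 1992.

\bibitem[Art71]{Ar} M. Artin, \emph{On the joins of Hensel rings}, Adv. Math. \textbf{7} (1971), 282--296.

\bibitem[BBD82]{BBD} A. Beilinson, J. Bernstein, and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem[BCR98]{BCR} J. Bochnak, M. Coste, and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem[BH61]{BH} A. Borel and A. Haefliger, \emph{La classe d'homologie fondamentale d'un espace analytique}, Bull. Soc. Math. France \textbf{89} (1961), 461--513.

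\bibitem[BK89]{BK89} J. Bochnak and W. Kucharz, \emph{Algebraic models of smooth manifolds}, Invent. Math. \textbf{97} (1989), 585--611.

\bibitem[BK93]{BK93} J. Bochnak and W. Kucharz, \emph{Algebraic cycles and approximation theorems in real algebraic geometry}, Trans. Amer. Math. Soc. \textbf{337} (1993), 463--472.

\bibitem[BL26]{BL} O. Benoist and S. Lerbet, \emph{Separating components of real algebraic varieties by cohomological invariants}, arXiv:2610.18562.

\bibitem[BW24]{BW} O. Benoist and O. Wittenberg, \emph{The Wu relations in real algebraic geometry}, arXiv:2405.11603.

\bibitem[CD15]{CD} D.-C. Cisinski and F. D\'eglise, \emph{Integral mixed motives in equal characteristic}, Doc. Math., Extra Vol. Merkurjev (2015), 145--194.

\bibitem[CEP71]{CEP} J. W. S. Cassels, W. J. Ellison, and A. Pfister, \emph{On sums of squares and on elliptic curves over function fields}, J. Number Theory \textbf{3} (1971), 125--149.

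\bibitem[CF64]{CF} P. E. Conner and E. E. Floyd, \emph{Differentiable periodic maps}, Springer, 1964.

\bibitem[CTP90]{CTP} J.-L. Colliot-Th\'el\`ene and R. Parimala, \emph{Real components of algebraic varieties and \'etale cohomology}, Invent. Math. \textbf{101} (1990), 81--99.

\bibitem[HK{\O}17]{HKO} M. Hoyois, S. Kelly, and P. A. {\O}stv{\ae}r, \emph{The motivic Steenrod algebra in positive characteristic}, J. Eur. Math. Soc. \textbf{19} (2017), 3813--3849.

\bibitem[HV11]{HV} J. Heller and M. Voineagu, \emph{Remarks on filtrations of the homology of real varieties}, arXiv:1110.1836.

\bibitem[Kol92]{Kol} J. Koll\'ar, in \emph{Trento examples}, Classification of irregular varieties, Lecture Notes in Math., vol.~1515, Springer, 1992, 134--139.

\bibitem[KS17]{KS} B. Kahn and R. Sujatha, \emph{Birational motives, II: triangulated birational motives}, Int. Math. Res. Not. (2017), 6778--6831.

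\bibitem[Kuc02]{K02} W. Kucharz, \emph{Algebraic cycles and algebraic models of smooth manifolds}, J. Algebraic Geom. \textbf{11} (2002), 101--127.

\bibitem[Kuc09]{K09} W. Kucharz, \emph{Cycles on algebraic models of smooth manifolds}, J. Eur. Math. Soc. \textbf{11} (2009), 393--405.

\bibitem[Mil80]{Mi} J. S. Milne, \emph{\'Etale cohomology}, Princeton University Press, 1980.

\bibitem[MVW06]{MVW} C. Mazza, V. Voevodsky, and C. Weibel, \emph{Lecture notes on motivic cohomology}, Clay Math. Monographs, vol.~2, Amer. Math. Soc., 2006.

\bibitem[Pfi67]{Pf} A. Pfister, \emph{Zur Darstellung definiter Funktionen als Summe von Quadraten}, Invent. Math. \textbf{4} (1967), 229--237.

\bibitem[Ser53]{Se} J.-P. Serre, \emph{Cohomologie modulo $2$ des complexes d'Eilenberg-MacLane}, Comment. Math. Helv. \textbf{27} (1953), 198--232.

\bibitem[Teh10]{Teh} J.-H. Teh, \emph{A homology and cohomology theory for real projective varieties}, Indiana Univ. Math. J. \textbf{59} (2010), 327--384.

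\bibitem[Voe03a]{V1} V. Voevodsky, \emph{Reduced power operations in motivic cohomology}, Publ. Math. IH\'ES \textbf{98} (2003), 1--57.

\bibitem[Voe03b]{V2} V. Voevodsky, \emph{Motivic cohomology with $\mathbf Z/2$-coefficients}, Publ. Math. IH\'ES \textbf{98} (2003), 59--104.

\end{thebibliography}
\end{document}
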